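\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb,enumerate,url,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{THEOREM A}
\newtheorem*{corB}{COROLLARY B}
\newtheorem*{corC}{COROLLARY C}
\numberwithin{equation}{section}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\cO{{\mathcal O}}
\def\cF{{\mathcal F}}
\def\cA{{\mathcal A}}
\def\cZ{{\mathcal Z}}
\def\fp{{\mathfrak p}}
\def\irr#1{{\rm Irr}(#1)}
\def\cf#1{{\rm CF}(#1)}
\def\cfo#1{{\rm CF}^0(#1)}
\def\cent#1#2{{\bf C}_{#1}(#2)}
\def\norm#1#2{{\bf N}_{#1}(#2)}
\def\zent#1{{\bf Z}(#1)}
\def\gen#1{\langle #1\rangle}
\def\br{{\rm br}}
\def\Tr{{\rm Tr}}

\begin{document}

\title{Character values of blocks with an isolated $p$-element}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Character correspondences, isolated elements, isotypies, picky $p$-elements}
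\subjclass[2010]{Primary 20C15, 20C20}

\begin{abstract}
Let $p$ be an odd prime and let $z$ be central in the fusion system of a $p$-block $B$ of a finite group $G$. We construct a canonical isotypy between $B$ and the corresponding block of $\cent Gz$, which gives character values at $z$ up to sign. This proves the block version of the $Z^*$-theorem at the level of characters, for all odd primes. The proof uses neither the classification of finite simple groups nor Alperin's weight conjecture.
\end{abstract}

\maketitle

\section{Introduction}

Alperin's main problem of block theory asks for rules that compute character values inside $p$-local subgroups. Moret\'o and Rizo have proposed such a rule for the {\it picky} elements, the $p$-elements contained in only one Sylow $p$-subgroup (see \cite{M}). Moret\'o, Navarro and Rizo \cite{MNR} established it for $p$-solvable groups with $p$ odd, and Souza \cite{So} extended their result. The argument of \cite{MNR} rests on the Glauberman correspondence, and so on the presence of normal $p'$-sections. Here we obtain a correspondence of the same kind in an arbitrary finite group, under a hypothesis on fusion alone.

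Let $B$ be a $p$-block of $G$, with maximal Brauer pair $(D,e_D)$ and fusion system $\cF$. The center $\zent\cF$ consists of the elements of $D$ that have no other $\cF$-conjugate. If $H\le G$, $b$ is a block of $H$ and $\chi\in\irr G$, we write $\chi^{(b)}$ for the part of $\chi_H$ that lies in $b$.

\begin{thmA}
Let $p$ be an odd prime, let $B$ be a $p$-block of a finite group $G$, and let $z\in\zent\cF$. Put $H=\cent Gz$, and let $b$ be the block of $H$ with $(\gen z,b)\le (D,e_D)$. Then there are a bijection $^*:\irr B\to\irr b$ and signs $\epsilon_\chi$ with the following properties.
\begin{enumerate}[(a)]
\item We have $\chi^{(b)}(g)=\epsilon_\chi\chi^*(g)$ for all $g\in H$ with $\cent G{g_p}\le H$. If no other $G$-conjugate of $z$ lies in $D$, then $\chi(g)=\epsilon_\chi\chi^*(g)$ whenever $z\in\gen g$.
\item The rational number $\epsilon_\chi|G:H|\chi^*(1)/\chi(1)$ is congruent to $1$ modulo $p$. In particular, $\chi$ and $\chi^*$ have the same height.
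\item The map $\chi\mapsto\epsilon_\chi\chi^*$ is an isotypy between $B$ and $b$.
\item The bijection commutes with the automorphisms of $G$ that fix $z$ and $b$, and with the Galois automorphisms over $\Q_p$ that fix $b$.
\end{enumerate}
\end{thmA}

\begin{corB}
Let $p$ be odd and let $(\zent\cF,b)\le(D,e_D)$. Then $B$ is isotypic to the block $b$ of $\cent G{\zent\cF}$. In particular, $B$ and $b$ have the same number of irreducible characters of each height, the same number of irreducible Brauer characters, and isomorphic centers.
\end{corB}

For picky elements we deduce the following, with no solvability assumption.

\begin{corC}
Let $p$ be odd, and let $x$ be a picky element of $G$, lying in the Sylow $p$-subgroup $P$. Let $e$ be a block of $\cent GP$ whose stabilizer in $N=\norm GP$ centralizes $x$, and put $b=e^{\cent Gx}$. Then there is a bijection $\chi\mapsto\chi'$ from $\irr{e^G}$ to $\irr{e^N}$ such that $\chi(1)_p=\chi'(1)_p$ and $\chi^{(b)}(g)=\pm\chi'^{(b)}(g)$ whenever $g_p=x$. The sign does not depend on $g$.
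\end{corC}

For principal blocks, Theorem A follows from the odd analogue of Glauberman's $Z^*$-theorem \cite{G}, whose known proofs use the classification (see \cite{GR}). For other blocks that theorem does not apply, since $z$ need not be central modulo ${\bf O}_{p'}(G)$. K\"ulshammer and Okuyama \cite{KO} proved that $k(B)\ge k(b)$ and $l(B)\ge l(b)$, and equality has been conjectured (see \cite{HKS}). Watanabe \cite{W1,W2} obtained the equalities and an isotypy when $D$ is abelian, and nilpotent blocks are covered by Brou\'e and Puig \cite{BP}. Biland \cite{Bi} constructed stable equivalences in the setting of a minimal counterexample to the odd $Z^*$-theorem. The two equalities also follow from Alperin's weight conjecture, a proof of which was recently announced in \cite{O}. That conjecture is a counting statement and provides no correspondence of heights or values. To our knowledge, Theorem A is new outside the cases just listed.

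The idea of attaching a central unit of $p$-power order to an isolated element is due to Robinson \cite{R}, for principal blocks. We construct such a unit for every block, as a quotient of two relative traces, and use a positivity argument to show that it moves the $p$-section of $z$ to the $p$-regular elements. The explicit formula for the unit then lets us glue the units of all the centralizers into a generalized character. Part (a) of Theorem A is false for $p=2$, as we show at the end of the paper.

\section{Preliminaries}

We follow \cite{N} for blocks and \cite{AKO} for Brauer pairs. Let $K$ be the extension of $\Q_p$ generated by the $|G|$-th roots of unity, with ring of integers $\cO$ and maximal ideal $\fp$. We fix an embedding of $K$ in $\C$. Let $R$ be the ring generated over $\Z$ by the $|G|_p$-th roots of unity. Only one prime of $R$ lies over $p$, so
\begin{equation}\label{ring}
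R[1/p]\cap\cO=R .
\end{equation}

We identify a block with its idempotent in $\zent{\cO G}$. This idempotent is supported on $p$-regular elements, and its coefficients are unramified over $\Q_p$. For $c\in\cO G$ and a $p$-element $x$, let $\br_x(c)$ be the part of $c$ supported on $\cent Gx$. Modulo $\fp$, this is the Brauer homomorphism.

Class functions are extended linearly to $\C G$. If $c\in\zent{\C G}$, we define $(c\varphi)(g)=\varphi(cg)$, so that $c\chi=\omega_\chi(c)\chi$ for $\chi\in\irr G$. We write $\varphi^0$ for the function that agrees with $\varphi$ on $p$-regular elements and vanishes elsewhere. For a block $B$, let $\cf B$ be the complex span of $\irr B$. The map $\varphi\mapsto\varphi^0$ commutes with multiplication by $B$, and it projects $\cf B$ orthogonally onto a subspace $\cfo B$. We regard the irreducible Brauer characters of $B$ as a basis of $\cfo B$. Their inner products lie in $\Z[1/p]$. Adjoints of linear maps are denoted by $\dagger$.

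A {\it Brauer element} of $G$ is a pair $(x,e)$, where $x$ is a $p$-element and $e$ is a block of $\cent Gx$. It {\it belongs} to the block $e^G$. The map $d^{(x,e)}$ takes a class function $\varphi$ of $G$ to the element of $\cfo e$ given by
$$(d^{(x,e)}\varphi)(y)=\varphi(xye)\qquad\text{for $p$-regular } y\in\cent Gx .$$
We use the following standard facts (see Chapter 5 of \cite{N}).
\begin{enumerate}
\item[(B1)] (Brauer's second main theorem.) If $e^G\ne B$, then $d^{(x,e)}$ vanishes on $\cf B$.
\item[(B2)] As $(x,e)$ runs over representatives of the $G$-classes of Brauer elements of $B$, the maps $d^{(x,e)}$ give an isometry of $\cf B$ onto the orthogonal sum of the spaces $\cfo e$. The adjoint of $d^{(x,e)}$ sends $\psi\in\cfo e$ to the class function that is $\psi(y)$ at $xy$ and is zero off the $p$-section of $x$.
\item[(B3)] If $\chi\in\irr G$, then $d^{(x,e)}\chi$ is an $R$-combination of Brauer characters.
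\end{enumerate}

We call a Brauer element {\it isolated} if no Brauer pair of $G$ contains two different $G$-conjugates of it. In the notation of the introduction, a Brauer element $(z,b)$ contained in $(D,e_D)$ is isolated exactly when $z\in\zent\cF$. In that case $b$ also has defect group $D$ and fusion system $\cF$.

Theorem A is trivial for $z=1$. So from now on $p$ is odd, $(z,b)$ is an isolated Brauer element with $z\ne1$, $H=\cent Gz$ and $B=b^G$. Let $\cZ$ be the $G$-class of $(z,b)$. A member of $\cZ$ is determined by its first entry. If $x$ is a $p$-element, we call a Brauer element $(w,f)$ of $\cent Gx$ {\it special} if $(w,f^{\cent Gw})\in\cZ$.

\begin{lem}\label{special}
Let $x$ be a $p$-element of $G$, let $C=\cent Gx$, and let $e$ be a block of $C$.
\begin{enumerate}[(a)]
\item If $e^G\ne B$, then no special element belongs to $e$. If $e^G=B$, then the special elements belonging to $e$ form one $C$-class, and they are isolated in $C$.
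\item The map $(x,f)\mapsto(x,f^{\cent Gx})$ induces a bijection from the $H$-classes of Brauer elements of $b$ to the $G$-classes of Brauer elements of $B$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The first claim is the transitivity of inclusion of Brauer pairs. Suppose that $e^G=B$, and choose a maximal Brauer pair containing $(x,e)$. It contains a member $(w,b')$ of $\cZ$, and $w$ is central in its defect group because $(z,b)$ is isolated. If $(\gen{x,w},f)$ is the subpair of this maximal pair, then $(w,f)$ is special and belongs to $e$.

If a Brauer pair $(A,f')$ of $C$ contained two special elements, then the Brauer pair $(\gen xA,f')$ of $G$ would contain two members of $\cZ$. So each maximal Brauer pair of $e$ contains at most one special element. These maximal pairs are $C$-conjugate and $C$ permutes the special elements, so (a) follows.

(b) If $(x,f)$ belongs to $b$, then $(z,f)$ is a special element of $\cent Gx$. By (a), each Brauer element $(x,e)$ of $B$ has a special element $(w,f)$, and after conjugating in $G$ we may assume that $w=z$. Hence the map is surjective. Suppose that $g\in G$ conjugates the image of $(x_1,f_1)$ to the image of $(x_2,f_2)$. Then $(z^g,f_1^g)$ and $(z,f_2)$ are special elements of the same block of $\cent G{x_2}$. By (a), we can multiply $g$ by an element of $\cent G{x_2}$ so that they coincide. Then $g\in H$ and $(x_1,f_1)^g=(x_2,f_2)$.
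\end{proof}

For a $p$-element $x$ and an integer $i$ prime to $p$, we define
$$t_x(i)=\sum_{(w,f)}w^if\ \in\ \zent{\cO\cent Gx},$$
where $(w,f)$ runs over the special elements of $\cent Gx$. We write $t(i)$ for $t_1(i)=\Tr_H^G(z^ib)$.

\begin{lem}\label{trace}
Let $C=\cent Gx$ and let $e$ be a block of $C$.
\begin{enumerate}[(a)]
\item If $e^G\neq B$, then $t_x(i)e=0$. If $(w,f)$ is a special element belonging to $e$, then $t_x(i)e=\Tr_{\cent Cw}^C(w^if)$.
\item We have $\br_z(t(i))\,b\equiv z^ib \pmod\fp$, and $t(i)$ is a unit of $\zent{\cO GB}$.
\end{enumerate}
\end{lem}

\begin{proof}
By (B1), the element $\Tr_{\cent Cw}^C(w^if)$ lies in the block $f^C$. Thus (a) follows from Lemma \ref{special}(a).

Let $(w,b')\in\cZ$. Every element in the support of $w^ib'$ has $p$-part $w^i$. Therefore $\br_z(w^ib')$ is zero if $w\notin H$, and is $w^i\br_z(b')$ otherwise. In the latter case $\br_z(b')$ is congruent to the sum of the blocks of $\cent Hw$ that induce $b'$. Summing over $\cZ$, we obtain $\br_z(t(i))\equiv t_z(i)$. Now $(z,b)$ is a special element of $H$, so $t_z(i)b=z^ib$ by (a). Hence $t(i)$ maps to a unit under a ring homomorphism from the local ring $\zent{\cO GB}$ to a nonzero ring, and so it is a unit.
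\end{proof}

Our generalized characters will come from the following construction, a variant of the crossed Burnside ring of \cite{OY}. Let $\Omega$ be a finite $H$-set, and let $g:\Omega\to G$ be equivariant, where $H$ acts on $G$ by conjugation. For each $p$-element $x\in H$, put
$$a_x=\sum_{\omega\in\Omega,\ \omega^x=\omega}g(\omega)\ \in\ \cO\cent Gx .$$
Let $\cA$ be the $\cO$-span of all the families $(a_x)$ obtained in this way. Taking products of $H$-sets shows that $\cA$ is a ring under componentwise multiplication. As a submodule of a free $\cO$-module of finite rank, it is closed in the $\fp$-adic topology.

\begin{lem}\label{virtual}
Let $(a_x)\in\cA$ and $\chi\in\irr G$. Define a class function of $H$ by $xy\mapsto\chi(xya_x)$, where $x$ is a $p$-element and $y\in\cent Hx$ is $p$-regular. Then this function is an $\cO$-combination of $\irr H$.
\end{lem}

\begin{proof}
We may assume that $(a_x)$ comes from one pair $(\Omega,g)$. By Brauer's characterization of characters over $\cO$, it is enough to consider the restriction to a subgroup $P\times Y$, where $P$ is a $p$-group and $Y$ is a cyclic $p'$-group. Every $\cO$-valued function on $Y$ is an $\cO$-combination of characters, so we may fix $y\in Y$ and work on $P$.

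Let $\omega\in\Omega$ have stabilizer $Q$ in $P$. The element $yg(\omega)$ centralizes $Q$. Decomposing a module for $\chi$ into the eigenspaces of this element, we see that $\psi(q)=\chi(qyg(\omega))$ is an $\cO$-combination of characters of $Q$. The $P$-orbit of $\omega$ contributes exactly $\psi^P(x)$ to $\chi(xya_x)$.
\end{proof}

For a $p$-element $x\in H$, let $b_x$ be the sum of the blocks of $\cent Hx$ that induce $b$.

\begin{lem}\label{families}
The families $(z)$, $(b_x)$ and $(t_x(i))$ belong to $\cA$.
\end{lem}

\begin{proof}
For $(z)$, take $\Omega$ to be a point. Since $\br_x(b)\equiv b_x\pmod\fp$ and $\cO/\fp$ is finite, $b_x$ is the limit of $\br_x(b)^{m!}$ as $m\to\infty$. The family $(\br_x(b))$ lies in $\cA$, as we see by taking for $\Omega$ the classes of $H$. Hence $(b_x)\in\cA$. In the same way, $t_x(i)$ is the limit, as $n=m!\to\infty$, of
$$\sum_{(w,b')\in\cZ,\ w^x=w}w^i\,\br_x(b')^n .$$
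Write $b'=\sum_h b'(h)h$. Then this sum runs over the $x$-fixed tuples $(w,h_1,\dots,h_n)$ with $h_j\in\cent Gw$, and its terms are $b'(h_1)\cdots b'(h_n)\,w^ih_1\cdots h_n$. The coefficients are constant on $H$-orbits of tuples, so we have a member of $\cA$.
\end{proof}

\section{The key result}

Let $\pi=1-\xi_0$, where $\xi_0$ is a primitive $p$-th root of unity. We begin with a statement on lattices.

\begin{lem}\label{lattice}
Let $L$ be a free $\cO$-module of finite rank $r$. Let $\omega\in\cO$ and $\sigma,\beta\in{\rm End}(L)$ satisfy $\sigma^p=1$ and
$$\sigma-\omega=\sum_{j=0}^{p-1}\sigma^j\beta\sigma^{-j}.$$
Then all the $p$-th roots of unity $\xi$ with $\xi-\omega\notin\pi\fp$ have the same multiplicity $m_\xi$ as eigenvalues of $\sigma$.
\end{lem}

\begin{proof}
In ${\rm End}(L)[X]$, put $A=X-\sigma$ and $S=\sum_{j=0}^{p-1}\sigma^jX^{p-1-j}$, so that $AS=SA=X^p-1$. Let $E=S\beta\sigma$. Each $X^n-\sigma^n$ is a multiple of $A$. Hence $E$ differs from $\sum_j\sigma^j\beta\sigma^{p-j}=\sigma-\omega$ by a left multiple of $A$, and we can write
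$$E=X-\omega+FA$$
with $F\in{\rm End}(L)[X]$. Multiplying on the right by $E=S\beta\sigma$ gives
\begin{equation}\label{almost}
E^2-(X-\omega)E=(X^p-1)F\beta\sigma .
\end{equation}
If $\xi^p=1$, then $E(\xi)$ maps $L$ into the $\xi$-eigenspace of $\sigma$, and acts on that eigenspace as $\xi-\omega$. So its characteristic polynomial is $(T-\xi+\omega)^{m_\xi}T^{r-m_\xi}$.

Now substitute $X=1+\pi s$, with $s$ an indeterminate. Then $X^p-1\in\pi^p\cO[s]$. Let $\delta$ generate the ideal $(\pi,1-\omega)$ of $\cO$, and put $a=(X-\omega)/\delta\in\cO[s]$ and $Y=E/\delta$. Since $\delta$ divides $\pi$ and $p>2$, equation \eqref{almost} shows that $Y^2-aY$ is a matrix over $\fp\cO[s]$. It follows that each eigenvalue $\lambda$ of $Y$, in an algebraic closure of $K(s)$, is integral over $\cO[s]$, and that $\lambda(\lambda-a)$ lies in every prime over $\fp\cO[s]$. As $\cO[s]$ is integrally closed, the characteristic polynomial of $Y$ lies in $\cO[s][T]$. It is congruent modulo $\fp$ to $(T-a)^mT^{r-m}$ for some $m$.

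Finally, put $s=(\xi-1)/\pi$. If $\xi-\omega\notin\pi\fp$, then $a$ becomes the unit $(\xi-\omega)/\delta$. Comparing the two characteristic polynomials, we get $m_\xi=m$.
\end{proof}

Since $p$ is odd, Lemma \ref{trace}(b) allows us to define
$$u=t(2)\,t(1)^{-1}\in\zent{\cO GB}.$$
This is a unit, and
\begin{equation}\label{bru}
\br_z(u^{\pm1})\,b\equiv z^{\pm1}b\pmod\fp .
\end{equation}

\begin{thm}\label{unit}
Let $\chi\in\irr B$. Then $\zeta_\chi=\omega_\chi(u)$ is a root of unity of $p$-power order, and $\zeta_\chi^{-1}d^{(z,b)}\chi$ is a $\Z$-combination of Brauer characters of $b$.
\end{thm}

\begin{proof}
Let $M$ be an $\cO G$-lattice affording $\chi$, and let $\omega=\omega_\chi(t(1))$, a unit of $\cO$. The element $c=zb-t(1)b$ commutes with $z$, and acts on $bM$ as $z-\omega$. By Lemma \ref{trace}(b), its coefficients on $H$ lie in $\fp$. They are unramified, so they are divisible by $p$. Also, $\gen z$ has no fixed points on $G\setminus H$. Hence
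$$c=\sum_{j=0}^{p-1}z^j\beta_0z^{-j}$$
for some $\beta_0\in\cO G$ that commutes with $z^p$.

Let $y\in H$ be $p$-regular, let $\alpha\in\cO\gen y$ be a primitive idempotent, and let $\mu$ be an $o(z)$-th root of unity. On the lattice
$$L=\{m\in\alpha bM\mid z^pm=\mu^pm\},$$
Lemma \ref{lattice} applies to $\sigma=\mu^{-1}z$, $\beta=\mu^{-1}\alpha b\beta_0$ and the scalar $\mu^{-1}\omega$. Let $\theta_\mu$ be the character of $H$ afforded by the $\mu$-eigenspace of $z$ on $K\otimes bM$. Letting $\alpha$ vary, we conclude that
$$\theta_\mu^0=\theta_{\mu\xi}^0\quad\text{whenever $\xi^p=1$ and neither $\mu$ nor $\mu\xi$ lies in $\omega+\pi\fp$.}$$

For $i$ prime to $p$ we have $\chi(z^iyb)=\sum_\mu\mu^i\theta_\mu(y)$, and the sum of $\mu^i$ over a coset of $\gen{\xi_0}$ is zero. Two different roots of unity of $p$-power order are never congruent modulo $\pi\fp$, so at most one $\mu$ lies in $\omega+\pi\fp$. If none did, then $\chi(zb)=0$, which is impossible because $\omega=|G:H|\chi(zb)/\chi(1)$. So there is exactly one, say $\zeta$, and
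$$\chi(z^iyb)=\zeta^i\,(\theta_\zeta-\theta_{\zeta\xi_0})(y).$$
Taking $y=1$ and $i=1,2$ gives $\omega_\chi(t(2))=\zeta\,\omega_\chi(t(1))$. Hence $\zeta_\chi=\zeta$, and the case $i=1$ is the second assertion.
\end{proof}

Thus $u$ acts on $\cf B$ as a unitary operator. We define
$$\gamma:\cf B\to\cfo b,\qquad\gamma(\varphi)=d^{(z,b)}(u^{-1}\varphi).$$
Its adjoint is $\gamma^\dagger=u\iota$, where $\iota$ is the adjoint of $d^{(z,b)}$. By (B2), $\gamma^\dagger$ is an isometric embedding. It takes $\cO$-valued functions to $\cO$-valued functions. Although $\gamma$ is defined by evaluation at $p$-singular elements, it turns out to depend only on $p$-regular values.

\begin{thm}\label{key}
The image of $\gamma^\dagger$ lies in $\cfo B$. Equivalently, $\gamma(\varphi)=\gamma(\varphi^0)$ for all $\varphi\in\cf B$.
\end{thm}

\begin{proof}
Let $P_0$ be the projection $\varphi\mapsto\varphi^0$ of $\cf B$, and consider the operator $\Pi=\gamma P_0\gamma^\dagger$ on $\cfo b$. It is Hermitian, with eigenvalues in $[0,1]$. If we prove that $\det\Pi=1$, then $\Pi$ is the identity. Then $\|P_0\gamma^\dagger\varphi\|=\|\gamma^\dagger\varphi\|$ for all $\varphi$, and we are done.

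First we work modulo $\fp$. Let $\psi$ be an $\cO$-valued class function of $G$, let $c=\sum_gc(g)g\in\zent{\cO G}$, and let $h\in H$. In the sum $(c\psi)(hb)=\sum_gc(g)\psi(ghb)$, the terms are constant on the orbits of $\gen z$ by conjugation. So the sum is congruent to $\psi(\br_z(c)hb)$. By \eqref{bru},
$$(u^{\pm1}\psi)(hb)\equiv\psi(z^{\pm1}hb)\pmod\fp .$$
Now let $\varphi\in\cfo b$ be $\cO$-valued, and let $y\in H$ be $p$-regular. Then
\begin{align*}
(\Pi\varphi)(y)=\bigl(u^{-1}(u\iota\varphi)^0\bigr)(zyb)
&\equiv(u\iota\varphi)^0(yb)\\
&=(u\iota\varphi)(yb)\equiv(\iota\varphi)(zyb)=\varphi(y).
\end{align*}
Therefore $\det\Pi\in1+\fp$.

Next, let $P_1=\gamma^\dagger\gamma=u\,\iota\,d^{(z,b)}u^{-1}$. This is an orthogonal projection of $\cf B$, and
$$\det\Pi=\det(P_1P_0P_1+1-P_1).$$
By (B3) and Theorem \ref{unit}, the matrices of $P_0$ and $P_1$ in the orthonormal basis $\irr B$ have entries in $R[1/p]$. By \eqref{ring}, $\det\Pi$ is a nonzero element of $R$. Every Galois automorphism of a cyclotomic field commutes with complex conjugation, so it carries these two matrices to Hermitian idempotent matrices. Hence all the conjugates of $\det\Pi$ lie in $(0,1]$. Their product is an integer, so $\det\Pi=1$.
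\end{proof}

\section{Proof of Theorem A}

We apply Section 3 inside every centralizer. Let $(x,f)$ be a Brauer element of $b$, and put $C=\cent Gx$ and $e=f^C$. By Lemma \ref{special}(a), $(z,f)$ is an isolated Brauer element of $C$ belonging to $e$. So we have a unit $u_e\in\zent{\cO Ce}$ and a map $\gamma_e:\cf e\to\cfo f$, defined as $u$ and $\gamma$ were. By (B2), there is a unique linear map $\Gamma:\cf B\to\cf b$ such that
\begin{equation}\label{def}
d^{(x,f)}\,\Gamma=\gamma_e\,d^{(x,e)}
\end{equation}
for every Brauer element $(x,f)$ of $b$.

\begin{lem}\label{isom}
The map $\Gamma^\dagger$ is an isometric embedding of $\cf b$ in $\cf B$. It commutes with $\varphi\mapsto\varphi^0$ and takes $\cO$-valued functions to $\cO$-valued functions.
\end{lem}

\begin{proof}
By Lemma \ref{special}(b), the summands in the decompositions (B2) of $\cf b$ and $\cf B$ correspond bijectively, and the summands with $x=1$ correspond to each other. By Theorem \ref{key}, $\Gamma^\dagger$ is the orthogonal sum of the isometric embeddings $\gamma_e^\dagger:\cfo f\to\cfo e$. Each of these preserves $\cO$-valued functions.
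\end{proof}

\begin{lem}\label{formula}
There is a family $(a_x)\in\cA$ such that
$$(\Gamma\varphi)(xy)=\varphi(xya_x)$$
for all $\varphi\in\cf B$, all $p$-elements $x\in H$ and all $p$-regular $y\in\cent Hx$. If $\cent Gx\le H$, then $(\Gamma\varphi)(xy)=\varphi(xyb_x)$.
\end{lem}

\begin{proof}
Let $C=\cent Gx$. By Lemma \ref{trace}, $t_x(i)e'$ is a unit of $\zent{\cO Ce'}$ if $e'$ is a block of $C$ inducing $B$, and is zero for the other blocks $e'$. Hence the limit
$$v_x=\lim_{m\to\infty}t_x(1)\,t_x(2)^{m!-1}$$
exists. If $(x,f)$ belongs to $b$ and $e=f^C$, then $v_xe=u_e^{-1}$ by Lemma \ref{trace}(a). Put $a_x=v_xzb_x$. Then $(a_x)\in\cA$ by Lemma \ref{families}.

Consider the class function $\varphi_x(c)=\varphi(xc)$ of $C$. We have $d^{(x,e)}\varphi=(e\varphi_x)^0$. So \eqref{def} and Theorem \ref{key} give
$$(\Gamma\varphi)(xyf)=\gamma_e(e\varphi_x)(y)=(ev_x\varphi_x)(zyf)=(v_x\varphi_x)(zyf).$$
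The last equality is (B1), applied in $C$. Summing over the blocks $f$ of $\cent Hx$ that induce $b$, and applying (B1) in $H$, we obtain
$$(\Gamma\varphi)(xy)=\varphi(xv_xzyb_x)=\varphi(xya_x).$$
If $C\le H$, then $e=f$ and $u_e=zf$ for each such $f$. In this case $a_x=b_x$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $\chi\in\irr B$ and $\eta\in\irr b$. By Lemmas \ref{formula} and \ref{virtual}, we have $[\Gamma\chi,\eta]\in\cO$. On the other hand, $d^{(x,e)}\chi=(e\chi_x)^0$, where $\chi_x(c)=\chi(xc)$, and $e\chi_x$ is an $R$-combination of $\irr e$. By Theorems \ref{key} and \ref{unit}, it follows that $d^{(x,f)}\Gamma\chi=\gamma_e(e\chi_x)$ is an $R$-combination of Brauer characters. Then (B2) and (B3) give $[\Gamma\chi,\eta]\in R[1/p]$. By \eqref{ring},
$$[\Gamma\chi,\eta]\in R .$$

Fix $\eta$. Since $\Gamma^\dagger$ is isometric, $\sum_\chi|[\Gamma\chi,\eta]|^2=1$. All the Galois conjugates of this equation hold too. A nonzero algebraic integer has a conjugate of absolute value at least $1$, so exactly one term of the sum is nonzero. Thus $\Gamma^\dagger\eta=\bar\epsilon\chi$ for some $\chi\in\irr B$ and some $\epsilon$ with $|\epsilon|=1$, and $\Gamma\chi=\epsilon\eta$. Now $\epsilon\eta^0=\gamma(\chi)$ by \eqref{def} with $x=1$, and this is a $\Z$-combination of Brauer characters by Theorem \ref{unit}. So $\epsilon$ is rational, and $\epsilon=\pm1$.

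The image of $\Gamma^\dagger$ is therefore spanned by a nonempty subset $\mathcal X$ of $\irr B$. By Lemma \ref{isom}, it is stable under $\varphi\mapsto\varphi^0$. Hence $[\chi^0,\psi]=0$ for $\chi\in\mathcal X$ and $\psi\in\irr B\setminus\mathcal X$. The graph on $\irr B$ defined by $[\chi^0,\psi]\ne0$ is connected (Theorem 3.19 of \cite{N}), so $\mathcal X=\irr B$. We have proved that $\Gamma$ is a bijective isometry, and that
$$\Gamma\chi=\epsilon_\chi\chi^*$$
for a bijection $^*:\irr B\to\irr b$ and signs $\epsilon_\chi$.

(a) Let $g=xy$, where $x=g_p$ and $\cent Gx\le H$. By Lemma \ref{formula} and (B1) in $H$,
$$\epsilon_\chi\chi^*(g)=\chi(xyb_x)=\chi^{(b)}(g).$$
Suppose now that $z\in\gen g$ and that no other $G$-conjugate of $z$ lies in $D$. Then $b$ is the only block of $H$ inducing $B$. So $b_x$ is the sum of all the blocks of $\cent Gx$ that induce $B$, and $\chi(xyb_x)=\chi(g)$ by (B1).

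(b) By the proof of Theorem \ref{unit}, $\omega_\chi(t(1))\equiv\zeta_\chi\equiv1\pmod\fp$. By (a), this number is $\epsilon_\chi|G:H|\chi^*(z)/\chi(1)$. Since $z$ is central in $H$, the quotient $\chi^*(z)/\chi^*(1)$ is a root of unity of $p$-power order, and the congruence follows. Thus $\chi$ and $\chi^*$ have the same defect. They have the same height because $B$ and $b$ share the defect group $D$.

(c) By Lemmas \ref{isom} and \ref{formula}, both $\Gamma$ and $\Gamma^{-1}=\Gamma^\dagger$ preserve $\cO$-valued functions and commute with $\varphi\mapsto\varphi^0$. So $\Gamma$ is a perfect isometry, by Proposition 4.1 of \cite{Br}. For $x\in D$, let $(\gen x,e)$ and $(\gen{x,z},f)$ be the subpairs of $(D,e_D)$. What we have proved, applied to $\cent Gx$, gives a perfect isometry $\Gamma_e:\cf e\to\cf f$. It depends only on $\gen x$, and it agrees with $\gamma_e$ on $\cfo e$. Hence \eqref{def} reads $d^{(x,f)}\Gamma=\Gamma_e\,d^{(x,e)}$. Since $B$ and $b$ have the same fusion system, this is the definition of an isotypy (Definition 4.6 of \cite{Br}).

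(d) The elements $a_x$ are constructed from $(z,b)$ without any choices. So an automorphism of $G$ fixing $z$ and $b$ preserves the family $(a_x)$, and an element of ${\rm Gal}(K/\Q_p)$ fixing $b$ fixes each $a_x$. By Lemma \ref{formula}, these automorphisms commute with $\Gamma$ on $\irr B$.
\end{proof}

\begin{proof}[Proof of Corollary B]
Let $z_1,\dots,z_r$ generate $\zent\cF$, and let $(\gen{z_1,\dots,z_j},b_j)$ be the subpairs of $(D,e_D)$, with $b_0=B$. Each $b_j$ has defect group $D$ and fusion system $\cF$. By Theorem A, $b_{j-1}$ and $b_j$ are isotypic, and we compose these isotypies. The last assertions hold for any perfect isometry, by Theorem 1.5 of \cite{Br}.
\end{proof}

\begin{proof}[Proof of Corollary C]
Write $C=\cent Gx$. We have $P\le C$ by hypothesis, and $C\le N$ because $x$ is picky. We claim that $(x,b)$ is isolated in $G$. Any maximal Brauer pair of $G$ containing $(x,b)$ has $P$ as its first entry. It is then a maximal pair of the block $b$ of $C$, so it is $C$-conjugate to $(P,e)$. Now suppose that $(P,e)$ contains $(x,b)^g$. Then $(P,e)^{g^{-1}}=(P,e)^c$ for some $c\in C$. So $cg$ stabilizes $(P,e)$, and $g\in C$ by hypothesis. This proves the claim.

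The same argument shows that $(x,b)$ is isolated in $N$. Theorem A gives bijections from $\irr{e^G}$ and from $\irr{e^N}$ to $\irr b$. We compose the first with the inverse of the second, and use parts (a) and (b).
\end{proof}

The hypothesis that $p$ is odd entered twice: in Lemma \ref{lattice}, and in the definition of $u$, where $z^2$ has to generate $\gen z$. Theorem A(a) does fail for $p=2$, because of the signs of Weil characters, the phenomenon also met in \cite{MNR}. Let $E$ be extraspecial of order $27$ and exponent $3$, and let $G=E\rtimes Q$, where $Q\le{\rm SL}(2,3)$ is quaternion of order $8$. Let $z$ be the involution of $Q$, so that $H=\zent E\times Q$. A faithful irreducible character of $E$ extends to a character $\chi$ of $G$ such that $\chi_Q$ is the sum of $1_Q$ and the irreducible character of degree $2$. The block of $\chi$ has defect group $Q$, and $z$ is the only involution in $Q$. We have $\chi(z)=-1$, while $\chi(g)=1$ for the six elements $g\in Q$ of order $4$. If (a) held, then $\chi^*$ would be linear, $\epsilon_\chi$ would be $-1$, and $\chi^*$ would take the value $-1$ on all six elements. This is impossible.

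Our methods do not decide whether $B$ and $b$ are always isotypic when $p=2$. Nor do they decide whether, for odd $p$, the isotypy of Theorem A comes from a Morita equivalence.

\end{document}
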